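# Ratio Limits for Geodesic Flows and Random Walks on Regular Covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the geodesic flow on a regular cover of a closed negatively curved manifold, with the Liouville measure or any other flip-invariant Gibbs measure. We prove that it is mixing in the sense of Hopf and Krickeberg if and only if the deck group is amenable. The proof rests on a matching of orbit segments that differ by one turn around a closed orbit with trivial monodromy. This matching gives a ratio limit theorem in the time variable without any amenability assumption. For random walks we show that ratios in the space variable need not converge: there is a finitely generated group on which simple random walk is aperiodic and fails the strong ratio limit property.

## 1. Introduction

This article concerns the probability that an orbit on an infinite cover lies in a given compact set at a given large time. For most deck groups no asymptotic formula is available, and one asks instead whether ratios of such probabilities converge. We characterize the covers on which the geodesic flow is mixing in this ratio sense (Theorem A), and we answer the strong ratio limit problem for random walks on groups in the negative (Theorem B). The main tool adapts a matching argument that Chaika and Khalil [CK] introduced for expanding twist tori.

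### 1.1. Geodesic flows on regular covers

Let $M$ be a closed connected manifold of negative sectional curvature. Let $\widehat M\to M$ be a connected regular cover with deck group $G$. We always exclude the universal cover, where every orbit escapes. Write $g_t$ for the geodesic flow on $X=T^1M$ and on $\widehat X=T^1\widehat M$.

Let $m$ be a *Gibbs measure* on $X$, that is, the equilibrium state of a Hölder potential, and let $\hat m$ be its lift to $\widehat X$. We call $m$ *flip-invariant* if it is preserved by $v\mapsto -v$. The Liouville and Bowen–Margulis measures are examples. For $f,f'\in C_c(\widehat X)$, set
$$\mathcal C_t(f,f')=\int f\cdot (f'\circ g_t)\,d\hat m .$$
Following Hopf and Krickeberg [Kr], the flow on $\widehat X$ is *mixing* if there is a function $A(t)>0$ such that
$$\lim_{t\to\infty}\frac{\mathcal C_t(f,f')}{A(t)}=\int f\,d\hat m\int f'\,d\hat m\qquad\text{for all } f,f'\in C_c(\widehat X).\tag{1.1}$$

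### 1.2. Motivating problems

**Problem 1.1.** On which regular covers is the geodesic flow mixing?

For $G=\mathbb Z^d$, mixing holds with $A(t)\asymp t^{-d/2}$. See Oh and Pan [OP] for locally symmetric spaces, and Dolgopyat, Nándori and Pène [DNP] for variable curvature. These proofs use harmonic analysis on $G$, as does Katsuda's recent count of closed geodesics in nilpotent covers [Ka].

For general amenable groups, earlier work gives exponential growth rates [Ro, St, DS1] and equidistribution of closed orbits [DS1]. In discrete time, Gomez and Terhesiu [GT] prove ratio limit theorems for certain group extensions of Gibbs–Markov maps.

The probabilistic counterpart of Problem 1.1 is older. Let $p_n$ be the $n$-th convolution power of a symmetric probability measure whose support is finite and generates $G$. Assume that the walk is aperiodic. It has the *strong ratio limit property* if $p_n(x)/p_n(e)$ converges for every $x\in G$.

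**Problem 1.2.** Does every such random walk have the strong ratio limit property?

Avez [Av] proved in 1973 that the limit is $1$ when $G$ is amenable; see [DS2] for non-symmetric walks. Gerl [Ge] proved that $p_{n+1}(e)/p_n(e)$ converges on every group. On non-amenable groups the property is usually deduced from a local limit theorem, such as Gouëzel's for hyperbolic groups [Go]. It is the standing hypothesis in the theory of ratio limit boundaries [Wo2, Do, DDG], and we know of no earlier example where it fails.

In continuous time, Problem 1.2 is Davies' conjecture on ratios of heat kernels [Dav], posed for Cayley graphs. Kozma [Ko] disproved the graph version of that conjecture, using a graph that is not vertex-transitive.

### 1.3. Main results

#### 1.3.1. Mixing on amenable covers

**Theorem A.** *Let $m$ be a flip-invariant Gibbs measure. The geodesic flow on $(\widehat X,\hat m)$ is mixing if and only if $G$ is amenable.*

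**Remark 1.3.**

1. No recurrence or growth condition is imposed on $G$. The proof identifies $A(t)$ as a weighted count of closed orbits with period in $[t,t+1]$.
2. Flip invariance cannot simply be dropped. If $G=\mathbb Z$ and $m$ has non-zero drift, then correlations decay exponentially, whereas (1.1) forces $A(t+1)/A(t)\to1$.

#### 1.3.2. Failure of the strong ratio limit property

Let $h_t=e^{-t}\sum_n t^np_n/n!$ denote the heat kernel of the walk.

**Theorem B.** *There is a residually finite group $G$ with a finite symmetric generating set $S$ such that simple random walk is aperiodic and $p_n(s)/p_n(e)$ does not converge for some $s\in S$. Likewise, $h_t(s)/h_t(e)$ does not converge as $t\to\infty$ for some $s\in S$.*

### 1.4. Ratio limits in time on arbitrary covers

The first step towards Theorem A needs neither amenability nor flip invariance.

**Theorem 1.4.** *For every cover and every Gibbs measure as in §1.1, there is $\kappa\ge0$ such that, for all non-zero $f,f'\ge 0$ in $C_c(\widehat X)$ and all $s\in\mathbb R$,*
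$$\lim_{t\to\infty}\frac{\mathcal C_{t+s}(f,f')}{\mathcal C_t(f,f')}=e^{-\kappa s}.$$

### 1.5. Organization of the article and proof ideas

Section 2 sets up the symbolic model and Section 3 gives examples. Section 4 states the key matching proposition and deduces Theorem 1.4. The proposition is proved in Section 5.

The idea comes from [CK, §8.1]. There, an orbit segment of length $t$ is matched with one of length $t-\ell$ by deleting a turn around a periodic orbit on which the cocycle is trivial. Matched segments have the same monodromy, so information averaged over time can be transferred to a single time.

In [CK] the Jacobian of the matching is controlled up to a constant. We need it up to a factor $1+o(1)$, after conditioning on a return whose probability may be exponentially small. We therefore perform the surgery at a uniformly chosen visit to the periodic orbit. We count these visits as Kesten counted patterns in self-avoiding walks [Ke2].

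Section 6 proves Theorem A. Once the time may be shifted freely, a ratio of correlations becomes the frequency of a word along closed orbits, and large deviations determine this frequency. This step follows the treatment of random walks by Dougall and Sharp [DS2].

Section 7 proves Theorem B by using the same principle in the other direction. It needs only the random walk case of the matching, which is Gerl's theorem. The ratios are controlled by a derivative of the spectral radius, and this derivative is unchanged by finite extensions. On free products in the regime discovered by Cartwright [Ca] (see also [Wo1, §9] and [CG]), the derivative jumps according to which factor dominates. We let the factors dominate in turn, much as the two halves of Kozma's graph do. Finite extensions keep each turn visible for a long time, a device used for growth functions in [KP].

### 1.6. Further open questions

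**Question 1.5.** Can the group in Theorem B be finitely presented?

**Question 1.6.** Is there a regular cover of a closed hyperbolic surface on which ratios of Liouville correlations fail to converge?

## 2. Preliminaries and Notation

We write $I^\eta$ for the closed $\eta$-neighborhood of an interval $I$. The letter $C$ denotes a constant that may change from line to line.

### 2.1. Symbolic coding

Let $\mathcal G$ be a finite, strongly connected, aperiodic directed graph, and let $\widehat{\mathcal G}\to\mathcal G$ be a regular covering with deck group $G$. Let $\Sigma$ and $\widehat\Sigma$ be the spaces of one-sided infinite paths, with shift $\sigma$. A finite path $a$ has $|a|$ edges and defines a cylinder $[a]$. A vertex counts as a path with no edges.

Fix Hölder functions $r>0$ and $\varphi$ on $\Sigma$ with $\sum_{\sigma x=y}e^{\varphi(x)}=1$ for all $y$. Let $\mu$ be the equilibrium state of $\varphi$. We use the same letters for the lifts to $\widehat\Sigma$.

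If a finite path $w$ ends where $y$ starts, put $\varphi(w|y)=\sum_{j<|w|}\varphi(\sigma^j(wy))$, and define $r(w|y)$ in the same way. Then $r(w|y)\asymp|w|$, and for Borel sets $B$ of paths starting at the end of $w$,
$$\mu(wB)=\int_Be^{\varphi(w|y)}\,d\mu(y).\tag{2.1}$$
By Hölder continuity, there is a sequence $\epsilon_j\downarrow0$, $j\geq 0$, such that
$$|\varphi(w|y)-\varphi(w|y')|+|r(w|y)-r(w|y')|\le\epsilon_j\tag{2.2}$$
whenever $y$ and $y'$ share their first $j$ edges.

The *period* of a closed path $c$ is $r(c|c^\infty)$. Let $\Lambda\subset\mathbb R$ be the group generated by the periods of closed paths in $\widehat{\mathcal G}$.

Let $\widehat\Omega$ be the space of two-sided paths in $\widehat{\mathcal G}$, with the invariant extension of $\mu$. Put $\tau(x,s)=(\sigma x,s-r(x))$. The suspension flow is translation in $s$ on $(\widehat\Omega\times\mathbb R)/\tau$.

**Proposition 2.1.** *Given $\widehat M$ and $m$, the data above can be chosen so that:*

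1. *there is a continuous, proper, bounded-to-one, $G$-equivariant map of the suspension onto $\widehat X$, which intertwines the flows and sends $\mu\times\mathrm{Leb}$ to a multiple of $\hat m$;*
2. *$\widehat{\mathcal G}$ is strongly connected;*
3. *$\Lambda$ is dense in $\mathbb R$.*

*Proof.* For (1), lift a sufficiently fine Markov family [Bo, BR] to $\widehat X$, as in [DS1]. The vertices of $\widehat{\mathcal G}$ are the lifted rectangles. The normalizations of $r$ and $\varphi$ are obtained by adding coboundaries [PP].

The non-trivial normal subgroup $\pi_1\widehat M$ of $\pi_1M$ has full limit set. Hence the flow on $\widehat X$ is topologically mixing [Eb], and the lengths of its closed orbits generate a dense subgroup of $\mathbb R$ [Dal].

By Baire's theorem, some orbit avoids the boundaries of all rectangles and is dense in forward time. Its itinerary visits every vertex infinitely often, which gives (2). Every closed orbit in $\widehat X$, traversed a bounded number of times, is the image of a closed orbit of the suspension. This gives (3). ∎

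From now on, $\widehat{\mathcal G}$ is assumed to be strongly connected.

### 2.2. Renewal measures

For a finite path $a$ in $\widehat{\mathcal G}$ and $y\in\widehat\Sigma$, define, in the spirit of [La],
$$\zeta_{a,y}=\sum_w e^{\varphi(w|y)}\,\delta_{r(w|y)}.$$
The sum is over paths $w$ in $\widehat{\mathcal G}$ that begin with $a$ and end where $y$ starts. Fix a vertex $o$ and a path $y_0\in\widehat\Sigma$ starting at $o$. Set
$$\zeta_0=\zeta_{o,y_0},\qquad Z(t)=\zeta_0[t,t+1],\qquad \kappa=-\limsup_{t\to\infty}\frac1t\log Z(t).$$
The normalization of $\varphi$ gives $Z(t)\ll t$, so $\kappa\ge0$. The powers of one closed path show that $\kappa<\infty$.

**Lemma 2.2.**

1. *We have $\zeta_{a,y}(I)\le C\zeta_{a',y'}(I^C)$ for all intervals $I$, where $C$ depends only on $a$, $a'$ and the initial vertices of $y$, $y'$.*
2. *Fix $C_0$ and put $q_T(\gamma)=\zeta_{o,\gamma y_0}[T-C_0,T+C_0]$ for $\gamma\in G$. There is $C$ such that, for all $k,T\ge1$,*
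$$q_T^{*k}(e)\le (CT)^k\,\zeta_0[k(T-C),k(T+C)].$$
3. *For all $a,y$ there is $L>0$ with $\zeta_{a,y}[t-L,t+L]=e^{-\kappa t+o(t)}$.*

*Proof.* For (1), attach fixed connecting paths to both ends of $w$ and use (2.2).

For (2), take paths counted by $q_T(\gamma_1),\dots,q_T(\gamma_k)$, where $\gamma_1\cdots\gamma_k=e$. Their translates concatenate to a closed path at $o$. By (2.2), both $\varphi$ and $r$ are additive up to $O(k)$. Each piece has $O(T)$ edges, so a closed path arises in at most $(CT)^k$ ways.

For (3), by (1) it suffices to bound $\zeta_0$ from below. Appending a suitable power of a fixed closed path shows that, for some $L$,
$$Z(s)\le C^{\,t-s+1}\,\zeta_0[t-L,t+L]\qquad(0\le s\le t).$$
Combine this with (2), taking $C_0=1$, $T$ large and $k=\lfloor t/(T+C)\rfloor$. We obtain
$$Z(T)^k\le (CT)^k\,e^{O(k+T)}\,\zeta_0[t-L,t+L].$$
Let $t\to\infty$, and then let $T\to\infty$ along a sequence realizing $\kappa$. ∎

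## 3. Examples

### 3.1. Examples for Theorem A

Every finitely generated group is a quotient of a closed surface group of large genus. Theorem A therefore gives mixing flows for every finitely generated amenable deck group. These include lamplighter groups, solvable Baumslag–Solitar groups and groups of intermediate growth.

### 3.2. Building blocks for Theorem B

The following groups are a variant of a construction of B. H. Neumann [Ne].

**Lemma 3.1.** *There are amenable, residually finite groups $\Gamma_k$ and non-injective surjections $\Gamma_1\to\Gamma_2\to\cdots$ with the following property. Some finite symmetric generating set $S_0\not\ni e$ of $\Gamma_1$ contains an element of order three and injects into every $\Gamma_k$, and the uniform measure $\nu_k$ on its image satisfies*
$$\sum_{n\ge0}(n+1)\,\nu_k^{*n}(e)\le 11/10 .\tag{3.1}$$

*Proof.* Consider $\prod_{j\ge k}\mathrm{Sym}(\mathbb Z/4^j\mathbb Z)$. Let $\xi$ be the rotation $x\mapsto x+1$ in each coordinate, and let $\beta$ be the cycle $(0\,1\,2)$ in each coordinate. The group $H_k=\langle\xi,\beta\rangle$ is residually finite.

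The elements $\xi^i\beta\xi^{-i}$, $0\le i\le n$, generate a finite group, because they act in the same way in all coordinates with $4^j>n+2$. Thus $H_k$ is an extension of a locally finite group by a cyclic group, and is amenable.

For $i=4^k+1$, the commutator $[\beta,\xi^i\beta\xi^{-i}]$ is non-trivial in coordinate $k$ and trivial in all later coordinates. So the projection $H_k\to H_{k+1}$ is not injective.

Put $\Gamma_k=H_k\times\mathbb Z^d$ and $S_0=\{\xi^{\pm1},\beta^{\pm1}\}\times\{-1,0,1\}^d$. Then $\nu_k^{*n}(e)\le u_n^d$, where $u_n$ is the return probability of the walk on $\mathbb Z$ with uniform steps in $\{-1,0,1\}$. We have $u_n<1$ for $n\ge1$, and $u_n\ll n^{-1/2}$. By dominated convergence, (3.1) holds for large $d$. ∎

## 4. The Key Matching Proposition and Proof of Theorem 1.4

Write $d\tilde\zeta_{a,y}(s)=e^{\kappa s}\,d\zeta_{a,y}(s)$.

**Proposition 4.1 (Key Matching Proposition).** *Fix $a$, $y$, a bounded interval $I$, a number $\ell$ in the closure of $\Lambda$, and $\eta>0$. There is $\delta>0$ such that, for all large $t$,*
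$$\tilde\zeta_{a,y}(t+I)\le e^\eta\,\tilde\zeta_{a,y}(t+\ell+I^\eta)+e^{-\delta t}.$$

We postpone the proof to Section 5.

### 4.1. Consequences

**Corollary 4.2.** *Suppose that $\Lambda$ is dense. For all $a,y$, the measures $\zeta_{a,y}(t+\cdot)/\zeta_{a,y}[t,t+1]$ converge vaguely to the multiple of $e^{-\kappa s}ds$ that gives mass one to $[0,1]$. Moreover, $\zeta_{a,y}[t,t+1]\asymp Z(t)=e^{-\kappa t+o(t)}$.*

*Proof.* Divide $\tilde\zeta_{a,y}(t+\cdot)$ by its mass on $[-L,L]$. This mass is $e^{o(t)}$ by Lemma 2.2(3), so the error term in Proposition 4.1 still tends to zero.

Any bounded interval is a finite union of short intervals, each of which can be translated into $(-L,L)$. Hence the normalized measures are locally bounded. By the proposition, every vague limit is translation invariant. It is therefore a multiple of Lebesgue measure, and it gives mass one to $[-L,L]$. This proves the first assertion. The second follows from the first and Lemma 2.2. ∎

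**Corollary 4.3 (Gerl [Ge]).** *An aperiodic simple random walk on a finitely generated group, with spectral radius $\rho$, satisfies $p_{n+1}(e)/p_n(e)\to\rho$.*

*Proof.* Let $\widehat{\mathcal G}$ be the Cayley graph, with $r=1$ and $\varphi=-\log|S|$. Then $\zeta_0=\sum_np_n(e)\delta_n$, $\Lambda=\mathbb Z$ and $e^{-\kappa}=\rho$. Supermultiplicativity and aperiodicity give $p_n(e)=\rho^ne^{o(n)}$. Apply Proposition 4.1 with $\ell=\pm1$. ∎

### 4.2. Proof of Theorem 1.4

By a partition of unity, the lift of $f\in C_c(\widehat X)$ to $\widehat\Omega\times\mathbb R$ has the form $\sum_nF\circ\tau^n$ with $F\in C_c(\widehat\Omega\times\mathbb R)$. We can take $F\ge0$ if $f\ge0$. Up to a fixed constant factor, $\int f\,d\hat m=\int F\,d\mu\,ds$, and $\mathcal C_t(f,f')$ equals
$$\mathcal C_t(F,F'):=\sum_{n\in\mathbb Z}\int F(x,s)\,F'(\tau^n(x,s+t))\,d\mu(x)\,ds .$$
This expression is unchanged when $F$ or $F'$ is composed with $\tau$.

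Call the functions $(1_{[a]}\otimes\chi)\circ\tau^j$, with $\chi\in C_c(\mathbb R)$ and $j\in\mathbb Z$, *elementary*. If $F$ depends only on $s$ and on the coordinates $\ge-j$ of $x$, then $F\circ\tau^j$ is a function on $\widehat\Sigma\times\mathbb R$. Consequently, every $F$ is a uniform limit of linear combinations of elementary functions, with supports in a fixed compact set. Also, every non-zero $F\ge0$ lies above a non-zero non-negative elementary function, and below a finite sum of such functions.

Take $F=1_{[a]}\otimes\chi$ and $F'=1_{[b]}\otimes\chi'$, and put $\psi(s)=\int\chi(u)\chi'(u-s)\,du$. For large $t$, (2.1) gives
$$\mathcal C_t(F,F')=\int_{[b]}\int\psi(s-t)\,d\zeta_{a,y}(s)\,d\mu(y).\tag{4.1}$$
The inner integral is $O(Z(t))$ uniformly in $y\in[b]$, by Lemma 2.2(1) and Corollary 4.2. That corollary and dominated convergence now give
$$\mathcal C_{t+s}(F,F')-e^{-\kappa s}\,\mathcal C_t(F,F')=o(Z(t)).\tag{4.2}$$
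If $\chi,\chi'\ge0$ are non-zero, Fatou's lemma also gives $\mathcal C_t(F,F')\gg Z(t)$.

For general $F,F'$, positivity yields $|\mathcal C_t(F,F')|\ll\|F\|_\infty\|F'\|_\infty Z(t)$, with a constant depending only on the supports. So (4.2) extends to all $F,F'$ by approximation. The lower bound extends to all non-zero $F,F'\ge0$. Dividing (4.2) by $\mathcal C_t(F,F')$ proves the theorem. ∎

## 5. Proof of the Key Matching Proposition

Let $\mathcal W$ be the set of paths in $\widehat{\mathcal G}$ from the initial vertex of $a$ to that of $y$. Give $w\in\mathcal W$ the weight
$$W(w)=e^{\varphi(w|y)+\kappa r(w|y)}.$$
By Lemma 2.2,
$$W\{w\in\mathcal W:|w|\le n\}\le e^{o(n)}.\tag{5.1}$$
Call $E\subset\mathcal W$ *negligible* if $W\{w\in E:|w|=n\}$ decays exponentially in $n$. For a non-empty path $u$ in $\mathcal G$, let $N_u(w)$ be the number of occurrences of $u$ in the projection of $w$, with overlaps allowed.

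Two non-empty paths $u,u'$ in $\mathcal G$ are *interchangeable* if they have lifts with the same initial vertex and the same terminal vertex. Since the covering is regular, replacing an occurrence of $u$ by $u'$ keeps a path in $\mathcal W$. Such a replacement changes $|w|$, $N_u$ and $N_{u'}$ by bounded amounts. By (2.2), it also changes $\log W$ by a bounded amount.

### 5.1. Counting the places where surgery is possible

**Lemma 5.1.** *Let $u,u'$ be interchangeable. Suppose that replacing $u$ by $u'$ always multiplies $W$ by at least $\lambda>0$. Then, for every $\varepsilon>0$, the set*
$$\{w\in\mathcal W:\ N_{u'}(w)\le\lambda N_u(w)-\varepsilon|w|\}$$
*is negligible.*

*Proof.* Let $E_0$ consist of the paths in this set with $n$ edges. Let $E_{j+1}$ consist of the paths obtained from members of $E_j$ by one replacement. Put $k=\lfloor\varepsilon' n\rfloor$, where $\varepsilon'>0$ is small in terms of $\varepsilon,\lambda,u,u'$. If $j<k$ and $w'$ is obtained from $w\in E_j$ by one replacement, then
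$$\lambda N_u(w)\ge N_{u'}(w')+\varepsilon n/2,\qquad N_{u'}(w')\le|w'|\le2n .$$

Replacement maps pairs (a path of $E_j$, an occurrence of $u$) injectively to pairs (a path of $E_{j+1}$, an occurrence of $u'$). Dividing $W(w)$ equally among the occurrences of $u$ in $w$, we get
$$W(E_j)\le\sum_{w'\in E_{j+1}}W(w')\,\frac{N_{u'}(w')}{N_{u'}(w')+\varepsilon n/2}\le\frac{W(E_{j+1})}{1+\varepsilon/4}.$$
By (5.1), it follows that $W(E_0)\le(1+\varepsilon/4)^{-k}e^{o(n)}$. ∎

**Lemma 5.2.** *For every non-empty path $u$ in $\mathcal G$ there is $b>0$ such that $N_u(w)\ge b|w|$ outside a negligible set.*

*Proof.* By strong connectivity of $\widehat{\mathcal G}$, each edge $v$ of $\mathcal G$ is interchangeable with a path $v'$ containing $u$. Apply Lemma 5.1 to these finitely many pairs, with a common $\lambda>0$. Outside a negligible set, for every edge $v$,
$$N_u(w)\ge N_{v'}(w)>\lambda N_v(w)-\varepsilon|w|.$$
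Since $\sum_vN_v(w)=|w|$, the lemma follows on taking $\varepsilon$ small. ∎

### 5.2. Conclusion of the proof of Proposition 4.1

The set of $\ell$ for which the proposition holds for all $I$ and $\eta$ is closed, and is closed under addition. It therefore suffices to treat $\pm\ell$, where $\ell$ is the period of a closed path $c$ in $\mathcal G$ whose lifts are closed.

The paths $u=c^j$ and $u'=c^{j+1}$ are interchangeable. For a path $puq$, we have
$$r(pu'q|y)-r(puq|y)=\big(r(p|c^{j+1}qy)-r(p|c^jqy)\big)+r(c|c^jqy).$$
By (2.2), this is within $2\epsilon_j$ of $\ell$. The same computation applies to $\varphi$. Put $\lambda=e^{\varphi(c|c^\infty)+\kappa\ell}$. Fix $j$ so large that each replacement changes $r$ by an amount within $\eta$ of $\ell$, and multiplies $W$ by a factor in $[\lambda e^{-\eta},\lambda e^{\eta}]$.

Apply Lemma 5.2 to $u$. Then apply Lemma 5.1, with $\varepsilon$ small, to the reverse replacement of $u'$ by $u$. Outside a negligible set $E$, we obtain
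$$N_u(w)\ge b|w|,\qquad N_{u'}(w)\le\lambda e^{2\eta}N_u(w).\tag{5.2}$$
Paths counted by $\tilde\zeta_{a,y}(t+I)$ have $|w|\asymp t$, so those in $E$ contribute an amount exponentially small in $t$.

Let $w\notin E$ be one of the remaining paths. Let $N^*(w)\ge N_u(w)-|a|$ be the number of occurrences of $u$ after its initial segment $a$. Replacing any one of them gives a path $w'$ counted by $\tilde\zeta_{a,y}(t+\ell+I^\eta)$. For large $t$, (5.2) implies $N_{u'}(w')\le\lambda e^{3\eta}N^*(w)$. Hence
$$\frac{W(w)}{N^*(w)}\le e^{4\eta}\,\frac{W(w')}{N_{u'}(w')}.$$
Sum over $w$ and over the chosen occurrence. Each $w'$ arises at most $N_{u'}(w')$ times, so for some $\delta>0$ and all large $t$,
$$\tilde\zeta_{a,y}(t+I)\le e^{4\eta}\,\tilde\zeta_{a,y}(t+\ell+I^\eta)+e^{-\delta t}.$$
Since $\eta$ is arbitrary, this proves the proposition for $\ell$. Exchanging $u$ and $u'$ proves it for $-\ell$. ∎

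## 6. Closed Orbits, Amenability, and Proof of Theorem A

We use the coding of Proposition 2.1. Consider the closed paths $w$ in $\mathcal G$, with a marked starting point, whose lifts are closed and whose period lies in $[t,t+1]$. Let $\Pi(t)$ be the sum of $e^{\varphi(w|w^\infty)}$ over these paths. Let $\Pi_a(t)$ be the sum over those that begin with the projection of $a$.

### 6.1. From closed orbits to orbit segments

**Proposition 6.1.** *If $\kappa=0$, then $\Pi(t)\asymp Z(t)$, and for all $a,y$,*
$$\zeta_{a,y}(t+\cdot)/\Pi(t)\longrightarrow\mu[a]\cdot\mathrm{Leb}\quad\text{vaguely.}$$

*Proof.* Put $z_t(a,y)=\zeta_{a,y}[t,t+1]$. By Corollary 4.2, it suffices to show that $z_t(a,y)/\Pi(t)\to\mu[a]$.

Fix $j$ with $\epsilon_j<1/10$. Write $U(t)\approx V(t)$ if $\limsup_t|\log (U/V)|$ is at most an absolute constant times $\epsilon_j$. By Corollary 4.2, translating the window $[t,t+1]$ by a fixed amount, or moving its endpoints by $\epsilon_j$, preserves $z_t$ up to $\approx$. So for $|a|\ge j$, (2.1) and (2.2) give:

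- (i) $z_t(a,y)\approx\Pi_a(t)$ if $y\in[a]$;
- (ii) $z_t(a,y)\approx z_t(a,y')$ if $y,y'$ share their first $j$ edges;
- (iii) $z_t(pa,y)/\mu[pa]\approx z_t(a,y)/\mu[a]$ for every path $p$ ending where $a$ starts.

For (i), the paths counted by $\zeta_{a,y}$ are exactly the closed paths beginning with $a$, and $y$ and $w^\infty$ both lie in $[a]$. For (iii), fix $x\in[a]$. Prefixing $p$ multiplies both the weights and the cylinder measure by $e^{\varphi(p|x)}$, and shifts lengths by $r(p|x)$, up to the errors in (2.2).

Summing (i) over the paths of length $j$ in $\mathcal G$ gives $\Pi(t)\asymp Z(t)=e^{o(t)}$.

Next we claim that, for every $a$,
$$\Pi_a(t)/\Pi(t)\to\mu[a].\tag{6.1}$$
The paths defining $\Pi(t)$, and their weights, are invariant under cyclic rotation. For large $t$, the ratio in (6.1) is therefore the weighted mean of the frequency of $a$ in $w^\infty$.

The pressure $P$ on $\Sigma$ satisfies $P(\varphi+s1_{[a]})=s\mu[a]+o(s)$ as $s\to0$ [PP]. By the exponential Chebyshev inequality, the closed paths with $n$ edges in which this frequency differs from $\mu[a]$ by more than $\varepsilon$ have total weight exponentially small in $n$. Since $n\asymp t$ and $\Pi(t)=e^{o(t)}$, this proves (6.1).

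Now let $|a|\ge j$ and let $y$ be arbitrary. Choose a path $p$ that begins with the first $j$ edges of $y$ and ends where $a$ starts. Choose $y'\in[pa]$. By (iii), (ii), (i) and (6.1), in that order,
$$\frac{z_t(a,y)}{\mu[a]}\approx\frac{z_t(pa,y)}{\mu[pa]}\approx\frac{z_t(pa,y')}{\mu[pa]}\approx\frac{\Pi_{pa}(t)}{\mu[pa]}\approx\Pi(t).$$
For arbitrary $a$, sum over its extensions of length $j\ge|a|$ to get $z_t(a,y)\approx\mu[a]\Pi(t)$. Finally, let $j\to\infty$. ∎

### 6.2. The role of amenability

The next lemma is a form of a theorem of Roblin [Ro]. We include a short proof.

**Lemma 6.2.** *If $G$ is amenable and $m$ is flip-invariant, then $\kappa=0$.*

*Proof.* Let $D\subset\widehat X$ be the set of unit vectors based in a bounded Borel fundamental domain for $G$ in $\widehat M$. Define a finitely supported probability measure on $G$ by
$$\pi_T(\gamma)=\hat m(D\cap g_{-T}\gamma D).$$
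The flip preserves $D$ and $\hat m$ and reverses time, so $\pi_T$ is symmetric. By Kesten's theorem [Ke1], a symmetric random walk on an amenable group has spectral radius one. Thus $\pi_T^{*k}(e)=e^{o(k)}$ along even $k$.

By Proposition 2.1(1), there is a finite set of vertices $V$ such that orbit segments of length $T$ from $D$ to $\gamma D$ are coded by paths from $V$ to $\gamma V$ with $r=T+O(1)$. Attach connecting paths of bounded length and use (2.1). This gives $\pi_T\le Cq_T$, with $q_T$ as in Lemma 2.2(2) and with constants independent of $T$.

That lemma, with $k\to\infty$, now yields $\kappa(T-C)\le\log(CT)$ for all large $T$. Hence $\kappa=0$. ∎

### 6.3. Proof of Theorem A

Suppose that $G$ is amenable. Lemma 6.2, Proposition 6.1 and dominated convergence in (4.1) give
$$\frac{\mathcal C_t(F,F')}{\Pi(t)}\to\mu[a]\,\mu[b]\int\chi\int\chi'$$
for elementary functions. The approximation in §4.2 then proves (1.1), with $A$ a constant multiple of $\Pi$.

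Conversely, suppose that (1.1) holds. Applying it to $f'$ and to $f'\circ g_s$ gives $\mathcal C_{t+s}/\mathcal C_t\to1$, so $\kappa=0$ by Theorem 1.4. By Proposition 6.1, $\Pi(t)=e^{o(t)}$. Thus the Gurevich pressure of $\varphi$ on $\widehat\Sigma$ is $0$, which is its pressure on $\Sigma$.

Stadlbauer [St] proved that, for a transitive group extension of a mixing subshift of finite type with a Hölder potential, equality of these two pressures forces the group to be amenable. This completes the proof. ∎

## 7. Free Products and Proof of Theorem B

With $\Gamma_k$ as in Lemma 3.1, put
$$Q_k=\Gamma_k*\Gamma_{k+1}\quad(k\text{ odd}),\qquad Q_k=\Gamma_{k+1}*\Gamma_k\quad(k\text{ even}).$$
There are natural surjections $Q_1\to Q_2\to\cdots$ that respect the order of the factors. Free products of residually finite groups are residually finite [Gr], so each $Q_k$ is residually finite.

Let $S_1,S_2$ be the copies of $S_0$ in the two factors, and let $S=S_1\sqcup S_2$. For a quotient $H$ of $Q_1$, define operators on $\ell^2(H)$ by
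$$P_if(x)=\frac1{|S_0|}\sum_{s\in S_i}f(xs),\qquad P(\alpha)=\alpha P_1+(1-\alpha)P_2\quad(0<\alpha<1).$$
Put $\rho_H(\alpha)=\|P(\alpha)\|$. The operator $P=P(1/2)$ defines simple random walk. This walk is aperiodic, because $S$ contains an element whose cube is trivial. Set
$$\Delta_n(H)=\frac{\sum_{s\in S_1}p_{2n}(s)-\sum_{s\in S_2}p_{2n}(s)}{|S_0|\,p_{2n}(e)} .$$
Define $\Delta'_t(H)$ in the same way, with $h_t$ in place of $p_{2n}$. We will find a group on which neither quantity converges.

### 7.1. The spectral radius of the free products

**Lemma 7.1.** *The function $\rho_{Q_k}$ is differentiable at $1/2$, and $(-1)^{k+1}\rho_{Q_k}'(1/2)>3/5$.*

The formula for the spectral radius obtained below is a case of [Wo1, §9]. We derive it directly.

*Proof.* By symmetry, assume that $k$ is odd, and write $Q_k=A_1*A_2$. For $0<z\le1$, let $U_i(x|z)=\sum_n\nu^{*n}(x)z^n$ be the Green function of $A_i$, where $\nu$ is uniform on $S_i$. Put $U_i(z)=U_i(e|z)$. By (3.1),
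$$\sum_xU_i(x|z)^2=(zU_i(z))'\le\frac{11}{10}.$$
Hence
$$1\le U_i(z)\le\frac{11}{10},\qquad b_i(z):=\sum_{x\ne e}\frac{U_i(x|z)^2}{U_i(z)^2}=\frac{(zU_i(z))'}{U_i(z)^2}-1\le\frac1{10}.\tag{7.1}$$

The value $U_2(1)$ is the sum of $U_1(x|1)$ over the non-trivial kernel of $A_1\to A_2$. Thus $\theta:=U_1(1)<U_2(1)$. For $\alpha$ near $1/2$, the equation
$$zU_2(z)=\theta(1-\alpha)/\alpha\tag{7.2}$$
therefore has a solution $z=z(\alpha)\in(0,1)$, smooth in $\alpha$. We claim that
$$\rho_{Q_k}(\alpha)=E(\alpha):=\alpha+\frac{1-\alpha}{z}-\frac\alpha\theta .$$

Put $f_1=U_1(\cdot|1)/\theta$ and $f_2=U_2(\cdot|z)/U_2(z)$. By (7.2), on the respective factors,
$$\alpha P_1f_1=\alpha f_1-\frac\alpha\theta\delta_e,\qquad(1-\alpha)P_2f_2=\frac{1-\alpha}zf_2-\frac\alpha\theta\delta_e .\tag{7.3}$$
For $x\in Q_k$, let $f(x)$ be the product of the values of $f_1$ and $f_2$ on the syllables of $x$. Every $x\neq e$ ends in exactly one of the two factors. So (7.3) gives $P(\alpha)f=Ef-(\alpha/\theta)\delta_e$. Since $f>0$, the Schur test yields $\rho_{Q_k}(\alpha)\le E$.

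Let $\bar f(x)$ be the same product with the initial $A_1$-syllable, if any, omitted. This function is left $A_1$-invariant. The equation $P(\alpha)\bar f=E\bar f$ holds outside $A_1$ by the same computation. It holds on $A_1$ because there $P_1\bar f=\bar f=1$.

Moreover, $\bar f\in\ell^2(A_1\backslash Q_k)$, since its squared norm is at most $\sum_n10^{-n}$ by (7.1). As $A_1$ is amenable, this representation is weakly contained in the regular representation. Therefore $E\le\rho_{Q_k}(\alpha)$, proving the claim.

At $\alpha=1/2$, equation (7.2) gives $zU_2(z)=\theta$ and $z'=-4\theta/\big(U_2(z)^2(1+b_2(z))\big)$. Consequently,
$$E'(1/2)=1-\frac1z-\frac{z'}{2z^2}-\frac1\theta=\frac{1-b_2(z)}{\theta(1+b_2(z))}-\Big(\frac1z-1\Big).$$
Here $1/z=U_2(z)/\theta\le11/10$. By (7.1), $E'(1/2)\ge\frac{90}{121}-\frac1{10}>\frac35$. ∎

### 7.2. Ratios on finite extensions

**Lemma 7.2.** *Suppose that $Q_1\to Q_k$ factors through a quotient $H$ of $Q_1$, and that $H\to Q_k$ has finite kernel. Then $(-1)^{k+1}\Delta_n(H)>1/2$ and $(-1)^{k+1}\Delta'_t(H)>1/2$ for all large $n$ and $t$.*

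*Proof.* Every symmetric walk satisfies $p_{2n}(x)\le p_{2n}(e)$. So even return probabilities on $H$ and on $Q_k$ differ by a factor of at most the order of the kernel. Hence $\rho_H=\rho_{Q_k}=:\rho$.

Let $v_n=P^n\delta_e/\|P^n\delta_e\|$. By Corollary 4.3,
$$\langle Pv_n,v_n\rangle=\frac{p_{2n+1}(e)}{p_{2n}(e)}\to\rho(1/2).$$
The functional $B\mapsto\langle B\delta_e,\delta_e\rangle$ is a trace on convolution operators, so $\langle(P_1-P_2)v_n,v_n\rangle=\Delta_n(H)$. It follows that
$$\langle Pv_n,v_n\rangle+(\alpha-\tfrac12)\,\Delta_n(H)=\langle P(\alpha)v_n,v_n\rangle\le\rho(\alpha).$$
Let $n\to\infty$, and then let $\alpha\to1/2$ from each side. This gives $\Delta_n(H)\to\rho'(1/2)$.

For the heat kernel, use the unit vectors $v_t$ proportional to $e^{tP/2}\delta_e$. Corollary 4.3 gives
$$\langle Pv_t,v_t\rangle=\frac{\sum_nt^np_{n+1}(e)/n!}{\sum_nt^np_n(e)/n!}\to\rho(1/2),$$
and the same argument shows that $\Delta'_t(H)\to\rho'(1/2)$. Lemma 7.1 finishes the proof. ∎

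### 7.3. Conclusion of the proof of Theorem B

Let $N_k$ be the kernel of $Q_1\to Q_k$, and let $B(R)$ be the ball of radius $R$ in $Q_1$. We construct finite index normal subgroups $Q_1=L_0\supset L_1\supset\cdots$ by induction.

Given $L_{k-1}$, put $K_k=L_{k-1}\cap N_k$. The group $Q_1/K_k$ embeds in $(Q_1/L_{k-1})\times Q_k$. It is therefore residually finite, and it maps onto $Q_k$ with finite kernel. By Lemma 7.2, there are $n_k,t_k>k$ such that $H=Q_1/K_k$ satisfies
$$(-1)^{k+1}\Delta_{n_k}(H)>\tfrac12,\qquad(-1)^{k+1}\Delta'_{t_k}(H)>\tfrac12 .\tag{7.4}$$

The values of $p_n$ on $S\cup\{e\}$ depend only on relations of length at most $n+1$. The series defining $h_{t_k}$ converges uniformly over all groups, and $h_{t_k}(e)\ge e^{-t_k}$. Hence there is $R_k\ge2$ such that (7.4) holds for every $H=Q_1/K$ with $K\cap B(R_k)=K_k\cap B(R_k)$.

By residual finiteness, we can choose a finite index normal subgroup $L_k$ with
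$$K_k\subset L_k\subset L_{k-1},\qquad L_k\cap B(R_k)=K_k\cap B(R_k).$$
This completes the induction. Since $N_k\subset N_{k+1}$, we have $K_k\subset K_{k+1}$.

Let $K=\bigcap_kL_k$ and $G=Q_1/K$. Then $G$ is residually finite, and $K_k\subset K\subset L_k$ for every $k$. Since $K_1$ is trivial and $R_1\ge2$, the set $S$ injects into $G\setminus\{e\}$.

Finally, $G$ satisfies (7.4) for every $k$. So neither $\Delta_n(G)$ nor $\Delta_t'(G)$ converges. These are fixed linear combinations of the ratios $p_{2n}(s)/p_{2n}(e)$, respectively $h_t(s)/h_t(e)$, over $s\in S$. Theorem B follows. ∎
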